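\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The affine scaling method is not polynomial, \\ even when started at the analytic center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the target of a path-following method is moved far ahead along the central path, the damped Newton step turns into the affine scaling step of Dikin. It is a long-standing question whether affine scaling solves linear programs in polynomially many iterations. We answer it in the negative. For every large $d$ we construct a linear program of encoding length polynomial in $d$ on which the method, started at the analytic center, needs more than $2^d$ iterations to halve the error in the objective. The bound holds for steps to the boundary of the Dikin ellipsoid, for steps of any fixed fraction of the way to the boundary of the feasible set, and for adaptive choices in a wide range. The failure is caused by the discretization error alone, since sufficiently short steps give a polynomial method. As an application, path-following methods lose polynomiality if the Newton decrement at which they place their target is made exponentially large.
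\end{abstract}

\section{Introduction} \label{sec:intro}

Interior-point methods solve linear programs by applying the Newton method to a barrier function. Let $X = \{ x \mid s_\alpha(x) \geq 0,\ \alpha = 1,\dots,n \}$ be a polytope on whose non-empty interior the affine functions $s_\alpha$, the \emph{slacks}, are positive. We wish to minimize $\langle c,x \rangle$ over $X$. The barrier $F = -\sum_\alpha \log s_\alpha$ defines the local norm $||v||_x = \sqrt{v^TF''(x)v}$, and its minimizer $x^c$ is the \emph{analytic center}. The minimizers of $F + \tau\langle c,\cdot \rangle$, $\tau \geq 0$, form the \emph{central path}. A damped Newton step towards the point with parameter $\tau_k$ reads
\begin{equation} \label{newton}
x_{k+1} = x_k - \gamma_k(F''(x_k))^{-1}(\tau_kc + F'(x_k)).
\end{equation}
Its length is $\gamma_k\rho_k$, where $\rho_k = ||\tau_kc + F'(x_k)||^*_{x_k}$ is the Newton decrement.

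A short-step method chooses $\tau_k$ maximal subject to $\rho_k \leq \overline{\lambda}$ for a small constant $\overline{\lambda}$, and doubles $\tau_k$ every $O(\sqrt{n})$ iterations \cite{NesNem94}. Hildebrand \cite{Hildebrand20} determined the exact worst case of one Newton step. This allowed him to raise $\overline{\lambda}$ to about $0.44$ and thereby to speed up the method. At the other end of the scale, for $\overline{\lambda} \to \infty$, the term $F'$ in \eqref{newton} becomes negligible, because its norm is at most $\sqrt{n}$. What remains is the \emph{affine scaling} method
\begin{equation} \label{AS}
x_{k+1} = x_k - t_k(F''(x_k))^{-1}c, \qquad t_k > 0.
\end{equation}
It was proposed by Dikin in 1967 with steps of unit length \cite{Dikin67}. It was rediscovered with steps of a fixed length below 1 \cite{Barnes86}, and with \emph{long steps}, which go a fixed fraction of the way to the boundary of $X$ \cite{VMF86}.

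We ask the following questions. Is method \eqref{AS} polynomial for one of the usual step lengths? If not, can it be made polynomial by a well-centered starting point, or by a better choice among steps of comparable length? The first question dates from the 1980s, and a negative answer has long been expected, see, e.g., \cite{Todd02}.

\medskip

We show that both answers are negative. For every large $d$ we give an explicit linear program of encoding length polynomial in $d$ with the following property (Theorem \ref{thm:main}). Start at or near the analytic center, and choose the $t_k$ in any way such that each step has length at least $1/d$ and divides no slack by more than $d$. Then after $2^d$ steps the error in the objective still exceeds half of its initial value. The result is stable under small perturbations of the steps, and it therefore extends to \eqref{newton} with large finite $\overline{\lambda}$. Some lower bound on the step length is necessary, because steps of length about $n^{-3/2}$ yield a polynomial method.

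The closest earlier result is due to Megiddo and Shub \cite{MegiddoShub89}. They showed that \emph{continuous} affine scaling trajectories which start close enough to the boundary can pass near all vertices of a Klee--Minty cube \cite{KleeMinty72}. The continuous trajectory through the analytic center, however, is the central path, and it is short. For the discrete method with long steps, convergence holds for fractions up to $2/3$ \cite{TsuchiyaMuramatsu95} and can fail for the fraction $0.999$ \cite{Mascarenhas97}. We know of no earlier bound, superpolynomial in the encoding length, for any of the usual convergent rules. The exponential bounds of \cite{ABGJ18} concern programs of exponential encoding length. The polynomial affine scaling methods of \cite{MAR90,RenegarSondjaja14} use directions different from \eqref{AS}.

Three ingredients of our construction have precedents. We generate exponentially many turns by nested absolute values, as in \cite{KleeMinty72,BenTalNemirovski01}. We drive the iterates to the boundary along a polygon with many vertices, a device which Powell \cite{Powell93} used to obtain a linear lower bound for Karmarkar's method. Finally, the discrete method remembers how often it has visited each facet, and rarely used facets have to be kept level with frequently used ones. Friedmann \cite{Friedmann11} overcame a difficulty of this kind, by other means, for Zadeh's simplex rule.

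In Section \ref{sec:dual} we rewrite the iteration in terms of the reciprocal slacks. The linear program is defined in Section \ref{sec:program}, and the basic inequalities for one step are derived in Section \ref{sec:weights}. In Section \ref{sec:launch} we show that the iterates come exponentially close to the boundary, and in Section \ref{sec:boundary} we follow them along it. The lower bound is assembled in Section \ref{sec:bound} and applied to concrete methods in Section \ref{sec:path}. Section \ref{sec:conclusion} interprets the results.

\section{The iteration in dual variables} \label{sec:dual}

In this section we specify the admissible steps and describe their effect on a single inequality. Throughout, $d$ is a sufficiently large integer, and
\begin{gather*}
N = 2^d, \qquad R = d^{16}, \qquad Q = R^5, \qquad W = Q^4, \\
\lambda = 2^{-R}, \qquad \epsilon = \lambda^{d+2}, \qquad B = 2^{R^2}, \qquad \kappa = 2^{-R^3}.
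\end{gather*}
Asymptotic notation refers to $d \to \infty$, with absolute constants. We write $O^*$ for a quantity of absolute value at most $2^{O(dR)}$. It is smaller than every fixed positive power of $B$.

A sequence $x_0,x_1,\dots$ of interior points is \emph{admissible} if $||x_0 - x^c||_{x^c} \leq \frac12$ and for every $k$ there is a $t > 0$ such that the step $\Delta x = -t(F''(x_k))^{-1}c$ satisfies, for all $\alpha$,
\begin{gather}
||\Delta x||_{x_k} \geq \frac1d, \qquad s_\alpha(x_k + \Delta x) \geq \frac{s_\alpha(x_k)}{d}, \label{adm} \\
\langle c,x_{k+1} \rangle = \langle c,x_k + \Delta x \rangle, \qquad \left| \frac{s_\alpha(x_k + \Delta x)}{s_\alpha(x_{k+1})} - 1 \right| \leq \frac1B. \label{pert}
\end{gather}
The exact method is the case $x_{k+1} = x_k + \Delta x$. We never consider more than $N$ steps. When we discuss one step, unmarked quantities are taken at $x_k$, a hat denotes the value at $x_{k+1}$, and $\Delta$ denotes the increment from $x_k$ to $x_k + \Delta x$.

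Call $z = 1/s$ the \emph{weight} and $f = -\Delta s/s^2$ the \emph{flow} of an inequality $s \geq 0$. By the definition of $\Delta x$,
\begin{equation} \label{flow}
\sum_\alpha f_\alpha\nabla s_\alpha = tc, \qquad ||\Delta x||^2 = \sum_\alpha (f_\alpha/z_\alpha)^2 = -t\langle c,\Delta x \rangle,
\end{equation}
and $\Delta x$ has the least norm among all displacements with the same change of the objective. The new weight is
\begin{equation} \label{update}
\hat z = (1 + \vartheta)\frac{z^2}{z - f} = (1 + \vartheta)(z + f + e), \qquad e = \frac{f^2}{z - f}, \qquad |\vartheta| \leq \frac1B.
\end{equation}
The term $e \geq 0$ is the discretization error. Put $\omega(f,z) = \frac{f^2}{z + |f|}$. Since $f \leq (1 - \frac1d)z$, we have
\begin{equation} \label{error}
\omega(f,z) \leq e \leq 2d\,\omega(f,z), \qquad f + e \leq d\max(f,0), \qquad \hat z \leq 2dz.
\end{equation}
The function $\omega$ is convex and positively homogeneous, hence subadditive. It increases with $|f|$, is 1-Lipschitz in $f$, and satisfies $\omega(2f,z) \leq 4\omega(f,z)$. It decreases with $z$, while $z + \omega(f,z)$ increases with $z$.

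A long step can have a negative flow which is much larger than the weight itself. The next lemma shows that this cannot happen often.

\begin{lemma} \label{lem:escape}
Let $m \leq N$, $B^{10} \leq A_0 \leq \dots \leq A_m \leq \exp(N^2)$, and $z_0 \leq A_0$. Suppose that $z_k > 0$ and $y_k \geq 0$ satisfy
\[ z_{k+1} \leq \Big(1 + \frac1N\Big)\frac{z_k^2}{z_k + y_k} + B, \qquad y_k \leq \min(A_k,Bz_k^2), \qquad k < m.
\]
Then $\sum_{k<m} y_k/A_k = O(d)$.
\end{lemma}

\begin{proof}
If $z_p \leq B^2$, then $z_k \leq 3B^2$ and $y_k \leq 9B^5$ for all $k \geq p$. The terms with $k \geq p-1$ then contribute at most 2. We may hence assume that all $z_k$ exceed $B^2$, so that $z_{k+1} \leq \exp(2/N)z_k^2/(z_k + y_k)$. The numbers $U_k = \exp(2k/N)A_k/z_k$ satisfy $U_0 \geq 1$ and
\[ U_{k+1} \geq U_k(1 + a_kU_k), \qquad a_k = \exp(-2)\,y_k/A_k \in [0,1].
\]
Let $\psi(U) = \log(1 + \log U)$. For $U \geq 1$ the difference $\psi(U(1 + aU)) - \psi(U)$ is concave in $a$ and vanishes at $a = 0$. At $a = 1$ it is at least $\log\frac32$, because $(1+U)^2 \geq 4U$. Therefore $\log\frac32 \cdot \sum_k a_k \leq \psi(U_m) = O(d)$.
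\end{proof}

\section{Construction of the linear program} \label{sec:program}

In this section we define the program, write down its flow equations, and locate its analytic center.

The variables are $h$, $\eta$, and an array $q_{ji}$ with rows $j = 1,\dots,d$ and columns $i = 0,\dots,R$. With $q_{00} = h$, introduce the affine functions
\[ u_j = \lambda q_{j-1,0} - \lambda^j2^{d-j}, \qquad \theta = \lambda^{-d}q_{d0}, \qquad Y = \sum_{j=1}^d q_{j0}, \qquad g = \frac{h}{N} + \kappa Y.
\]
Put $\theta_i = \frac23 - \frac{i}{3R}$ for $1 \leq i \leq R$ and $\eta_l = -2 + \frac{l}{Q}$ for $1 \leq l \leq Q$. Define $\varphi_Q(\eta) = \eta$ and $\varphi_{l-1}(\eta) = \varphi_l(\eta) + (\eta - \eta_l)/Q$. The slopes of the $\varphi_l$ lie in $[1,2]$. The program ${\cal P}_d$ is to \emph{maximize $h$} subject to
\begin{gather}
\sum_{j=1}^d (q_{ji} - q_{j,i-1}) = \epsilon(\theta - \theta_i), \qquad i = 1,\dots,R, \label{equalities} \\
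s_{ji}^{\pm} = q_{ji} \mp u_j \geq 0 \quad \mbox{for all } j,i, \qquad h + 4N \geq 0, \label{counter} \\
\varphi_l(\eta) - g \geq 0, \quad l = 0,\dots,Q, \qquad 10 - \eta \geq 0 \quad (W \mbox{ copies}). \label{polygon}
\end{gather}
We work in the affine space defined by \eqref{equalities}. We call \eqref{counter} the \emph{counter} and \eqref{polygon} the \emph{polygon}, and split the local norm accordingly as $||\cdot||^2 = ||\cdot||_{\rm cnt}^2 + ||\cdot||_{\rm pol}^2$. The first $Q+1$ inequalities in \eqref{polygon} are the \emph{sides}. There are $n = (1 + o(1))W \leq 2d^{320}$ inequalities, and all coefficients are rationals with $O(R^3)$ bits.

The smaller slack in the cell $(j,i)$ is $\sigma_{ji} = q_{ji} - |u_j|$. For the column sums $\Sigma_i = \sum_j \sigma_{ji} \geq 0$, equations \eqref{equalities} become
\begin{equation} \label{columns}
\Sigma_i - \Sigma_{i-1} = \epsilon(\theta - \theta_i).
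\end{equation}
Let $T_0(h) = h$ and $T_j(h) = |T_{j-1}(h) - 2^{d-j}|$. By induction on $j$, every feasible point satisfies
\begin{equation} \label{tent}
|u_j - \lambda^j(T_{j-1}(h) - 2^{d-j})| \leq \Sigma_0, \qquad |q_{j0} - \lambda^jT_j(h)| \leq \Sigma_0.
\end{equation}
On $[0,N]$ the function $T_d$ equals 1 at the even and 0 at the odd integers, and is affine in between. At each integer in $(0,N)$ exactly one of $T_1,\dots,T_d$ vanishes, and the others are at least 1. Thus if $\Sigma_0$ is very small, then $\theta$ sweeps $N$ times through $[0,1]$ as $h$ runs from $0$ to $N$.

Since $q_{ji} \geq 0$ and $g \leq \eta \leq 10$, the feasible set is bounded. If $-4N \leq h \leq 0$ or $N \leq h \leq 9N$, then the values $q_{j0} = \lambda^jT_j(h)$, $q_{ji} = q_{j0} + \frac{\epsilon}{d}\sum_{l \leq i}(\theta - \theta_l)$ satisfy \eqref{equalities},\eqref{counter} and give $g = h/N + o(1)$. Hence the optimal value $h^*$ is at least $9N$. Moreover, $\min_l \varphi_l(-\frac52) = -\frac72 + o(1)$, so there is a feasible point $x'$ with $\eta = -\frac52$. Taking $h = 0$, $\eta = 1$ and small positive $\sigma_{j0}$ we get an interior point.

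\medskip

Denote the weights and flows of the counter by $z_{ji}^{\pm},f_{ji}^{\pm}$, and put
\begin{gather*}
Z_{ji} = z_{ji}^+ + z_{ji}^-, \qquad K_j = \sum_i Z_{ji}, \qquad m_i = \min_j Z_{ji}, \qquad M = \sum_i m_i, \\
p_{ji} = f_{ji}^+ + f_{ji}^-, \qquad S_j = \sum_i (f_{ji}^+ - f_{ji}^-), \qquad \Phi = \sum_{j,i} (|f_{ji}^+| + |f_{ji}^-|).
\end{gather*}
The quantity $M$ is the weight which all rows have in common, and $\Gamma = \max_j K_j/M$ is the \emph{imbalance}. From $Z_{ji} \leq 2/\sigma_{ji}$ we get
\begin{equation} \label{mass}
\Sigma_i \leq \frac{2d}{m_i}.
\end{equation}
Let $V$ be the total weight of the sides, $f_l$ their flows, and $t' = \sum_l f_l$. Let $f_h$ be the flow of $h + 4N \geq 0$ and $f_\eta$ that of one copy of $10 - \eta \geq 0$. With multipliers $\pi_1,\dots,\pi_R$ for the partial sums of \eqref{equalities}, the first relation in \eqref{flow} reads
\begin{gather}
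p_{ji} = \pi_i \quad (i \geq 1), \qquad p_{j0} = \pi_0 + \lambda S_{j+1}, \qquad \sum_{i=0}^R \pi_i = \kappa t', \label{flow_q} \\
t = \lambda S_1 + \frac{t'}{N} - f_h, \qquad \sum_l \varphi_l'f_l = Wf_\eta. \label{flow_h}
\end{gather}
Here the last equation in \eqref{flow_q} defines $\pi_0$, and $S_{d+1} = -\lambda\sum_i i\pi_i$. Note that $|S_j| \leq \Phi$ for all $j \leq d+1$. All cells of a column thus carry nearly the same flow. This is the purpose of \eqref{equalities}.

\begin{lemma} \label{lem:start}
At the first point of an admissible sequence we have $\eta < -2$, $V = \Theta(W)$, and $M,K_j = \Theta(\kappa W)$. In every step $t' \geq 0$ and $t'\Delta g = ||\Delta x||^2_{\rm pol}$.
\end{lemma}

\begin{proof}
From $F'(x^c) = 0$ we get $\sum_\alpha s_\alpha(x')/s_\alpha(x^c) = n$. Keeping only the $W$ copies yields $\eta(x^c) \leq -\frac52 + o(1)$. Also $\eta \geq g \geq -4$. The weights at $x^c$ satisfy \eqref{flow_q},\eqref{flow_h} in place of the flows, with $t = 0$. Hence $V = \Theta(W)$, and each of $M,K_1,\dots,K_d$ equals $\kappa V + O(\lambda\sum_j K_j) = (1 + o(1))\kappa V$. Passing to $x_0$ changes every slack by a factor of at most 2, and $\eta$ by $O(W^{-1/2})$.

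By \eqref{flow_h} the sum of $-f_\alpha\Delta s_\alpha$ over the polygon equals $t'\Delta g$, which is the claimed identity. If $\Delta g = 0$, then all flows of the polygon vanish. It remains to exclude $\Delta g < 0$.

Let $\xi$ minimize $||\cdot||_{\rm cnt}$ among the displacements which change $h$ by $\Delta h > 0$. After elimination of $q_{11},\dots,q_{1R}$ this is a weighted least squares problem of full column rank in $O(dR)$ unknowns. Its matrix entries are integer multiples of $\lambda^2$ bounded by 2, and its right-hand sides are bounded by $\Delta h$. Whatever the positive weights, the solution of such a problem is a convex combination of the solutions of its non-singular square subsystems \cite{BenTalTeboulle90}. By Cramer's rule $\xi$ therefore changes $Y$ by at most $2^{O(dR^2)}\Delta h \leq \Delta h/(\kappa N)$, and so does not decrease $g$. If $\Delta g < 0$, then a convex combination of $\xi$ and $\Delta x$ leaves $g$ unchanged. Setting its $\eta$-component to zero gives a displacement with the same $\Delta h$ and smaller norm than $\Delta x$, a contradiction.
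\end{proof}

\section{Evolution of the weights} \label{sec:weights}

In this section we compare the growth of the common weight $M$ with that of the row weights $K_j$. Call a step \emph{balanced} if $\Gamma \leq 2^{d^3}$ at its initial point and at all earlier iterates. \emph{Up to the end of Section \ref{sec:boundary} all steps considered are balanced.}

By \eqref{flow_q} and $t' \geq 0$, the flows in a row sum to at least $-\lambda\Phi$. A positive flow is at most the corresponding weight. Hence $\Phi \leq 2\sum_j K_j + d\lambda\Phi$, and
\begin{equation} \label{Phi}
\Phi \leq 3d\,2^{d^3}M.
\end{equation}
By \eqref{error} and the properties of $\omega$, the weight of the cell $(j,i)$ at $x_k + \Delta x$ is at least
\[ Z_{ji} + p_{ji} + \omega(p_{ji},Z_{ji}) \geq m_i + \pi_i + \omega(\pi_i,m_i) - 2|p_{ji} - \pi_i|.
\]
Here $|p_{ji} - \pi_i|$ vanishes for $i \geq 1$ and is at most $\lambda\Phi$ for $i = 0$.

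For an upper bound, solve the equations $f^+ + f^- = p$ and $(s^+)^2f^+ - (s^-)^2f^- = 2\Delta u$ in each cell. This gives
\begin{equation} \label{pair}
f_{ji}^{\pm} = \beta_{ji}^{\pm}p_{ji} \pm G_{ji}, \qquad \beta_{ji}^{\pm} = \frac{(z_{ji}^{\pm})^2}{(z_{ji}^+)^2 + (z_{ji}^-)^2} \leq \frac{2z_{ji}^{\pm}}{Z_{ji}}, \qquad G_{ji} = \frac{\Delta u_j}{q_{ji}^2 + u_j^2}.
\end{equation}
The $G_{ji}$ of one row have a common sign, and we put $G_j = \sum_i G_{ji}$. Since $\omega(\beta^{\pm}p,z^{\pm}) \leq 4\frac{z^{\pm}}{Z}\omega(p,Z)$, the two errors in a cell add up to at most
\[ 8d\,\omega(p_{ji},Z_{ji}) + 4d|G_{ji}| \leq 8d\,\omega(\pi_i,m_i) + 8d|p_{ji} - \pi_i| + 4d|G_{ji}|.
\]
Now sum both estimates over $i$. By \eqref{Phi}, the terms of order $d\lambda\Phi$ and the effect of $\vartheta$ in \eqref{update} together amount to less than $\lambda^{1/2}M$. We arrive at the following inequalities.

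\begin{lemma} \label{lem:step}
Let $\mu = \kappa t' + \sum_i \omega(\pi_i,m_i) \geq 0$. Then
\[ \hat M \geq M + \mu - \lambda^{1/2}M, \qquad \hat K_j \leq K_j + 8d\mu + 4d|G_j| + \lambda^{1/2}M.
\]
In particular, if a run of consecutive steps takes $M$ from $M'$ to $M''$, then $M'' \geq (1 - o(1))M'$ and $\sum \mu \leq M'' - M' + \lambda^{1/4}M''$. \qed
\end{lemma}

Only the term $G_j$ can thus let a row run away from the others. To control it we divide the range of $h$ into the intervals $J_0 = [-4N,\frac14]$ and
\[ I_\nu = [\nu + \tfrac14,\nu + \tfrac34], \quad 0 \leq \nu < N, \qquad J_\nu = [\nu - \tfrac14,\nu + \tfrac14], \quad 0 < \nu < N.
\]
A step is \emph{inside} an interval if the values of $h$ at both of its ends lie in it. Since $h$ increases, the steps inside an interval are consecutive.

\section{Departure from the central path} \label{sec:launch}

In this section we treat the interval $J_0$. We show that the imbalance stays moderate there, while the passage along the polygon makes $M$ exponentially large.

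For $h \in J_0$ every feasible point has $u_1 < 0 < u_2,\dots,u_d$, and
\begin{equation} \label{ray}
|u_j| = \lambda^j(2^{d-j} - h) + \sum_{l<j} \lambda^{j-l}\sigma_{l0}, \qquad Y = \sum_j \lambda^j(2^{d-j} - h) + \sum_j b_j\sigma_{j0}
\end{equation}
with constants $b_j \in [1,2]$. In particular, $\theta \geq 1 - h \geq \frac34$. By \eqref{columns} the sum $\Sigma_0$ is then the least of the $\Sigma_i$, and \eqref{mass} gives $\Sigma_0 = O(dR/M)$.

In a step inside $J_0$ we therefore have $|\Delta u_j| \leq \lambda^j\Delta h + O(\lambda dR/M)$. From $Z_{ji} \geq 1/q_{ji}$ we get $|G_j| \leq |\Delta u_j|\min(K_j/|u_j|,K_j^2)$, and hence
\[ |G_j| \leq \Big( \frac{\Delta h}{1 - h} + \lambda^{1/2} \Big)K_j.
\]
Over all steps inside $J_0$ the factors in parentheses sum to at most $1 + \int_{J_0}\frac{dh}{1-h} = O(d)$. Lemma \ref{lem:step} now yields $K_j \leq 2^{O(d^2)}(K_j(x_0) + 8d\sum\mu) \leq 2^{O(d^2)}M$.

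\medskip

We turn to the polygon. As $t' \geq 0$, no step multiplies $V$ by less than $1 - 1/B$, and so $V = \Omega(W)$ throughout. The slacks of the sides form a convex sequence in $l$ with second differences $Q^{-2}$. All but at most two of them are hence at least $\frac{1}{2Q^2}$, and the least one is at most $4/V$.

Let \emph{turn $l$} be the first step which ends at a point with $\eta \geq \eta_l$. At its end some side $l' \geq l$ has slack at most $4/\hat V$. At its beginning this slack is $O(d/V)$ by \eqref{error}. There $\eta < \eta_l$, and so the sides $l-1$ and $l$ also have slack $O(d/V)$. Since at most two sides have so small a slack, the turns are distinct steps, and they occur in the order of $l$.

Consider turn $l < Q$. At both of its ends $\eta < -1$ and hence $h \leq -N$. At its beginning $\eta = \eta_l - o(1)$, which implies $g \geq -\frac52 - o(1)$. Moreover, $M = \Omega(\kappa W)$ gives $\kappa\Sigma_0 = O(dR/W)$ and $\kappa Y = o(1)$, so that $h \geq -3N$. Let $\zeta$ be the larger of the two values $|f|/z$ of the sides $l-1,l$. These two sides determine $\eta$ and $g$, whence $|\Delta\eta|,|\Delta g| = O(dQ\zeta/V)$. The other inequalities of the polygon contribute only $O(d^2\zeta^2/Q)$ to the squared norm. Thus $\zeta \leq ||\Delta x||_{\rm pol} \leq 2\zeta$. There are two cases.

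If $\zeta \geq \frac{1}{4d}$, then by \eqref{error} and Lemma \ref{lem:start}
\begin{equation} \label{case1}
\hat V \geq (1 + \Omega(d^{-3}))V, \qquad t' \geq \frac{\zeta^2}{\Delta g} = \Omega\Big(\frac{V}{d^2Q}\Big).
\end{equation}

If $\zeta < \frac{1}{4d}$, then $||\Delta x||_{\rm cnt} \geq \frac{1}{2d}$. By \eqref{ray} we have $-\Delta Y \leq 2\lambda\Delta h + 2\Sigma_0$, and therefore $\Delta h/N = \Delta g - \kappa\Delta Y = O(Q/W)$. Let $\xi$ be the tangent vector which increases $h$ by $N$, keeps all $\sigma_{j0}$ fixed, and changes the $\sigma_{ji}$ of every other column by a common factor. It changes $|u_j|$ by $\lambda^jN \leq |u_j|$ and $\Sigma_i$ by $i\epsilon N \leq \Sigma_i$. So it changes no slack of the counter by more than its value, and $\frac{\Delta h}{N}||\xi||_{\rm cnt} = o(1/d)$. The vector $v = \Delta x - \frac{\Delta h}{N}\xi$ leaves $h$ fixed. By \eqref{ray} it changes $Y$ by an amount $v_Y$ with $|v_Y| \leq 2\Sigma_0||v||_{\rm cnt}$. Applying \eqref{flow} to $v$ we find
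\[ (1 - o(1))||\Delta x||_{\rm cnt}^2 \leq \langle \Delta x,v \rangle_{\rm cnt} = -\kappa t'v_Y \leq (2 + o(1))\kappa t'\Sigma_0||\Delta x||_{\rm cnt}.
\]
Hence $\kappa t' = \Omega(M/(d^2R))$, and by Lemma \ref{lem:step}
\begin{equation} \label{case2}
\hat M \geq (1 + \Omega(d^{-2}R^{-1}))M.
\end{equation}

One of the cases occurs in at least $Q/3$ turns. If it is the first, then after the last of these turns $M \geq \kappa t' \geq \kappa\exp(\Omega(Q/d^3))$ by \eqref{case1}. If it is the second, then $M$ reaches $\kappa\exp(\Omega(R^4/d^2))$ by \eqref{case2}. Both values exceed $2B^{11}$. A step which ends at $h > -N$ ends at $\eta > -1$, and so comes after all turns $l < Q$. This proves the following.

\begin{lemma} \label{lem:launch}
After every step inside $J_0$ we have $\Gamma \leq 2^{O(d^2)}$. If a step ends at a point with $h > -N$, then $M \geq B^{11}$ at both of its ends. \qed
\end{lemma}

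\section{Behaviour of the iterates near the boundary} \label{sec:boundary}

In this section we study the iterates after $M$ has become large. They have to follow the oscillations of $T_d$. The imbalance can grow only by a limited factor on an interval $J_\nu$, and this growth is undone on the next interval $I_\nu$.

Consider a step which ends at $h > -N$. Some column $i$ has $\hat m_i \geq B^{11}/(R+1)$. Each of its cells contains an inequality with slack at most $2/\hat m_i$ at the end of the step, and hence at most $4d/\hat m_i$ at its beginning. Thus $\Sigma_i \leq B^{-10}$ on the whole segment $[x_k,x_{k+1}]$. Put $\theta_0 = +\infty$, $\theta_{R+1} = -\infty$. From \eqref{columns} and $\theta \geq 0$ we obtain on this segment
\[ \theta_{i+1} - B^{-9} \leq \theta \leq \theta_i + B^{-9}, \qquad \Sigma_0 \leq \epsilon R \leq \lambda^{d+1}.
\]
Together with \eqref{tent} this gives the next lemma.

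\begin{lemma} \label{lem:jump}
Along a step which ends at $h > -N$ we have $\Sigma_0 \leq \lambda^{d+1}$ and $|\theta - T_d(h)| \leq \lambda$, and $T_d(h)$ stays in one of the intervals $[\theta_{i+1} - 2\lambda,\theta_i + 2\lambda]$, $0 \leq i \leq R$. In particular, no step jumps over an interval $I_\nu$. \qed
\end{lemma}

In a step inside $I_\nu$, or inside $J_\nu$ with $\nu > 0$, all slacks and their increments are $O^*$. An inequality of weight $O^*$ therefore has flow $O^*$. As $0 \leq g \leq \eta \leq g + 4/V \leq 2$, this applies to $f_h$, $f_\eta$ and $f_0,\dots,f_{Q-1}$. By \eqref{flow_h} we get $t' = O^*$ and $\lambda S_1 = t + O^*$.

Call row $j$ \emph{regular} on the interval if $T_j$ has no zero there. Then $u_j$ has a constant sign $\varsigma_j$, and $|u_j| \geq \lambda^j/5$. In each cell of the row the inequality with the larger slack has flow $O^*$. Hence $G_j = O^*$ and $S_j = \varsigma_j\sum_i p_{ji} + O^*$. Put $r_0 = 1$ and $r_j = \varsigma_1\cdots\varsigma_j\lambda^{-j}$. If the rows $1,\dots,j$ are regular, then induction with \eqref{flow_q} yields
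\begin{equation} \label{chain}
\sum_i p_{ji} = r_jt + O^*, \qquad \lambda S_{j+1} = r_jt + O^*.
\end{equation}

\begin{lemma} \label{lem:J}
A run of steps inside $J_\nu$, $\nu > 0$, multiplies $\Gamma$ by at most $2^{O(d^2)}$.
\end{lemma}

\begin{proof}
Exactly one row $j$ is not regular. The value $\theta$ has distance at least $\frac{1}{13}$ from $[\frac13,\frac23]$. By \eqref{columns} all columns but one have $\Sigma_i \geq \epsilon/13$, and each of these contains a cell with flow $O^*$. By \eqref{flow_q} the flows of all cells of the array then satisfy $|p| \leq 2\lambda\Phi + O^*$. Now \eqref{pair} gives $\Phi \leq 3|G_j| + O^*$, and consequently
\[ |S_j - 2G_j| \leq \sum_i |p_{ji}| \leq |G_j| + O^*.
\]
Let $\varsigma$ be the sign of $r_{j-1}$. Since $\lambda S_j = r_{j-1}t + O^*$ with $t > 0$, the negative part of $\varsigma G_j$ is $O^*$. The same then holds for each $\varsigma G_{ji}$.

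Let $M_0$ be the value of $M$ at the start of the run. By \eqref{error}, \eqref{Phi} and \eqref{pair}, a step multiplies the weight of a regular row by at most $1 + \lambda^{1/2}$. These weights hence at most double during the run. In particular, $M \leq 2^{d^3+1}M_0$, and so $|p_{ji}| \leq \lambda^{1/2}M_0$ throughout.

Fix a cell of row $j$ and drop its indices. Suppose that its weight $Z$ is at some time at least $M_0$, and consider the steps from the first such time on. At that time $Z$ is at most the larger of $2dM_0$ and its value at the start of the run. Afterwards $Z$ stays above half of its running maximum, because $\hat Z \geq (1 - 1/B)(Z + p)$. Let $A$ be twice this running maximum, let $y = \max(\varsigma G,0)$, and let $z$ be the weight of that inequality of the cell whose flow is $\beta p - \varsigma G$.

We verify the hypotheses of Lemma \ref{lem:escape}. By \eqref{pair} we have $|\beta p| \leq 4\lambda^{1/2}z$. The recursion for $z$ then follows from \eqref{update} if $\varsigma G \geq 0$, and from \eqref{error} otherwise. The flow of the other inequality of the cell is at most $Z$, which gives $y \leq A$. The formula for $G$ gives $y \leq 2|\Delta u_j|z^2 \leq Bz^2$. Finally, $B^{10} \leq A \leq 2(2d)^N$ by Lemmas \ref{lem:start}, \ref{lem:launch} and \eqref{error}.

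Thus $\sum y/A = O(d)$. By \eqref{error} we have $\hat Z/Z \leq 1 + O(dy/A) + \lambda^{1/4}$, and so $Z$ grows by a factor $2^{O(d^2)}$. Summing over the cells and using $M_0 \leq K_j$ at the start of the run, we find that $K_j$ also grows by at most $2^{O(d^2)}$. The claim follows because $M \geq M_0/2$.
\end{proof}

On $I_\nu$ the common weight has to move through all columns, one after another. We show that it cannot do so without growing.

\begin{lemma} \label{lem:I}
If the iterates traverse $I_\nu$, then the steps inside $I_\nu$ together multiply $M$ by at least $2^{d^3}$.
\end{lemma}

\begin{proof}
Fix $i \in \{2,\dots,R-1\}$ and let $h_i \in I_\nu$ solve $T_d(h_i) = \theta_i$. By Lemma \ref{lem:jump} no step jumps over the window $|h - h_i| \leq 3\lambda$, and every step which meets it is inside $I_\nu$. We claim that the steps starting in the window together multiply $M$ by at least $1 + d^{-12}/4$. Since the windows are disjoint and $R = d^{16}$, the lemma then follows from Lemma \ref{lem:step}.

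Suppose the claim is false. Let $M_0$ be the value of $M$ at the first iterate in the window, and put $T = \epsilon M_0$. By Lemma \ref{lem:step}, all these steps have $M = (1 + o(1))M_0$ and $\mu \leq d^{-12}M_0/3$. Hence $|\pi_l| \leq d^{-6}M_0$ for all $l$.

\emph{The flows.} In the window every column $l \not= i-1,i$ has $\Sigma_l \geq \epsilon/(4R)$. Hence $m_l = O^*$, and $\pi_l = O^*$ if $l \not= 0$. Let $j^*$ be a row which maximizes $\sigma_{j0}$ at the beginning of the step. Then $p_{j^*0} = O^*$. All rows are regular, so \eqref{chain} shows that the inequality with slack $\sigma_{j0}$ has flow
\begin{equation} \label{gauge}
f_{(j)} = (r_j - r_{j^*})t + O^*.
\end{equation}
It also shows that $\pi_{i-1} + \pi_i = r_{j^*}t + O^*$ and $(i-1)\pi_{i-1} + i\pi_i = -\lambda^{-2}r_dt + O^*$. Therefore
\begin{equation} \label{pi}
|\pi_{i-1}|,|\pi_i| = (1 + o(1))\frac{t}{\epsilon} + O^*, \qquad t \leq 2d^{-6}T.
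\end{equation}

Of the columns $i-1,i$, let $a$ be the one with the smaller sum $\Sigma$ to the left of the window, and $b$ the other. At the iterate preceding the window $m_b = O^*$ by \eqref{columns},\eqref{mass}, and by \eqref{error} the same holds at the first iterate in it. At the iterate following the window $m_a = O^*$. Thus $m_a$ falls from $(1 - o(1))M_0$ to $O^*$, while one step lowers it by at most $|\pi_a| + 2M_0/B$. There is hence a run ${\cal S}$ of steps which all start with $M_0/3 \leq m_a \leq 2M_0/3$ and for which $\sum_{\cal S}|\pi_a| \geq M_0/4$. In this run $m_b \geq M_0/4$. By \eqref{mass} and \eqref{pi},
\begin{equation} \label{run}
\Sigma_{i-1},\Sigma_i \leq \frac{8d}{M_0} \quad \mbox{in } {\cal S}, \qquad \sum_{\cal S} t \geq \frac{T}{5}.
\end{equation}

\emph{The objective.} From $q_{j0} = \varsigma_ju_j + \sigma_{j0}$ we get $h = \pm\theta - \sum_j r_j\sigma_{j0} + const$. From \eqref{columns} we get $\theta = \theta_i + (\Sigma_i - \Sigma_{i-1})/\epsilon$ and $\Sigma_0 = \Sigma^* + i\Sigma_{i-1} - (i-1)\Sigma_i$, where $\Sigma^* = \frac{\epsilon i(i-1)}{6R}$. For each choice of $j^*$ this gives an identity of affine functions
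\begin{equation} \label{objective}
h = C - r_{j^*}\Sigma^* + C'\Sigma_{i-1} + C''\Sigma_i - \sum_j (r_j - r_{j^*})\sigma_{j0},
\end{equation}
in which $C$ does not depend on $j^*$, and $|C'|,|C''| \leq 2/\epsilon$.

If a step in ${\cal S}$ has $t \geq \sqrt{B}$, then $|f_{(j)}| \geq \sqrt{B}$ for $j \not= j^*$, and $\sigma_{j0}^2 = |\Delta\sigma_{j0}/f_{(j)}| = O^*B^{-1/2}$. So the step starts at $h = C - r_{j^*}\Sigma^* + O^*B^{-1/4}$. For different $j^*$ these ranges are disjoint, and $h$ increases. The steps with $t < \sqrt{B}$ contribute at most $N\sqrt{B}$ to the sum in \eqref{run}. Hence there are a run ${\cal S}' \subset {\cal S}$ and one fixed row $j^*$ such that
\[ \sum_{{\cal S}'} t \geq \frac{T}{6d}, \qquad f_{(j)} = (r_j - r_{j^*})t + O(B^{2/3}) \quad \mbox{in all steps of } {\cal S}'.
\]

\emph{A step which is too long.} By \eqref{pi} we can split ${\cal S}'$ at an iterate $\bar x$ into two parts, each with $\sum t \geq T/(15d)$. We show that at $\bar x$
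\begin{equation} \label{stiff}
1/\sigma_{j0} \geq A_{(j)} := d^{-3}T|r_j - r_{j^*}|, \qquad j \not= j^*.
\end{equation}
If $r_j > r_{j^*}$, then summing \eqref{update} over the first part gives $1/\sigma_{j0} = \Omega(T(r_j - r_{j^*})/d)$, which suffices. If $r_j < r_{j^*}$ and \eqref{stiff} fails, apply Lemma \ref{lem:escape} to the second part, with $z = 1/\sigma_{j0}$, $y = \max(-f_{(j)},0)$ and the constant value $A_{(j)}$. Its hypotheses hold by \eqref{update}, \eqref{error}, \eqref{pi} and $B^{11} \leq M_0 \leq (2d)^N$. It yields $\sum y = O(dA_{(j)})$, whereas $\sum y = \Omega(d^2A_{(j)})$ by the choice of $\bar x$. This proves \eqref{stiff}.

In the step starting at $\bar x$ every slack $s$ changes by at most $s||\Delta x||$. By \eqref{run}, \eqref{objective} and \eqref{stiff} we get $\Delta h \leq (32d + d^4)||\Delta x||/T$. But then \eqref{flow} and \eqref{adm} give
\[ t = \frac{||\Delta x||^2}{\Delta h} \geq \frac{T}{2d^5},
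\]
in contradiction to \eqref{pi}.
\end{proof}

\section{Lower bound on the number of iterations} \label{sec:bound}

In this section we remove the assumption that the steps are balanced, and count them.

Suppose that an admissible sequence reaches $h > N - \frac14$ within $N$ steps, and stop it when this first happens. We show by induction that all its steps are balanced. The first one is, by Lemma \ref{lem:start}. Let all steps leading to an iterate with $h \leq N - \frac14$ be balanced.

Inside $I_\nu$ all $G_j$ are $O^*$. By Lemma \ref{lem:step}, a run of steps inside $I_\nu$ which takes $(M,\Gamma)$ from $(M',\Gamma')$ to $(M'',\Gamma'')$ satisfies
\begin{equation} \label{reset}
\Gamma'' \leq \frac{M'}{M''}\Gamma' + O(d).
\end{equation}
By Lemma \ref{lem:I} we therefore have $\Gamma = O(d)$ at the last iterate in every traversed interval $I_\nu$. On $J_0$ we have $\Gamma \leq 2^{O(d^2)}$ by Lemma \ref{lem:launch}.

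No $I_\nu$ is jumped over. The current iterate is hence reached from one of the iterates just mentioned by at most two steps which change the interval, one run inside some $J_\nu$, and one run inside some $I_\nu$. A single step multiplies $\Gamma$ by $O(d)$. Lemma \ref{lem:J} and \eqref{reset} now give $\Gamma \leq 2^{O(d^2)} < 2^{d^3}$ at the current iterate. This completes the induction.

By Lemma \ref{lem:jump} each of the $N$ intervals $I_\nu$ then contains an iterate, which is neither the first nor the last. So more than $N$ steps were made, contrary to our assumption. Since $h^* \geq 9N$ and $h(x_0) \geq -4N$, we have proved our main result.

\begin{theorem} \label{thm:main}
For all sufficiently large $d$, the linear program ${\cal P}_d$ has a bounded feasible set, at most $2d^{320}$ inequalities, and encoding length polynomial in $d$. Every admissible sequence for ${\cal P}_d$ satisfies
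\[ h^* - h(x_k) > \tfrac12\,(h^* - h(x_0)), \qquad k = 0,\dots,2^d.
\]
In particular, this holds for method \eqref{AS} started at the analytic center, with any step lengths obeying \eqref{adm}. \qed
\end{theorem}

\section{Application to affine scaling and path-following methods} \label{sec:path}

In this section we check that the classical methods generate admissible sequences, and we show that much shorter steps behave differently.

Method \eqref{AS} is invariant under affine changes of coordinates. We may eliminate equations \eqref{equalities}, or take the slacks as variables. The theorem thus covers both the dual method for programs in inequality form and the primal method for programs in standard form.

Fix $\delta \in (0,1)$. If the step has length $\delta$, or if its largest relative change of a slack is $\delta$, or if it goes the fraction $\delta$ of the way to the boundary, then \eqref{adm} holds for large $d$. To treat steps of unit length, let ${\cal P}_d'$ be the program ${\cal P}_d$ with every inequality listed twice. This changes neither the center nor the directions, and multiplies the local norm by $\sqrt2$. A step of length between $2/d$ and 1 for ${\cal P}'_d$ hence satisfies \eqref{adm} for ${\cal P}_d$.

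Now consider a Newton step \eqref{newton} for ${\cal P}_d'$ with $\tau_k > 0$, $\rho_k \geq B^2$ and $2/d \leq \gamma_k\rho_k \leq 1$. Write $F' = ac + v$ with $v$ orthogonal to $c$ in the dual local metric. Both terms have norm at most $\sqrt{2n}$, and so $\tau_k + a > 0$. The step is the sum of an affine scaling step with $t = \gamma_k(\tau_k + a)$ and of the vector $-\gamma_k(F'')^{-1}v$. The latter preserves the objective and has length at most $\sqrt{2n}B^{-2}$. Hence \eqref{adm} and \eqref{pert} hold, and Theorem \ref{thm:main} has the following consequence.

\begin{theorem}
For large $d$, each of the following methods, started at the analytic center, needs more than $2^d$ iterations to halve the error in the objective:
\begin{itemize}
\item affine scaling with any of the three rules above and any fixed $\delta \in (0,1)$, on ${\cal P}_d$;
\item Dikin's method with steps of unit length, on ${\cal P}_d'$;
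\item the path-following method \eqref{newton} with $\tau_k$ maximal subject to $\rho_k \leq \overline{\lambda}$ and with $\gamma_k = \frac{1}{1+\rho_k}$, for any $\overline{\lambda} \geq 4^{d^{32}}$, on ${\cal P}_d'$. \qed
\end{itemize}
\end{theorem}

For comparison we record an elementary positive result, in the spirit of the primal-dual analysis in \cite{MAR90}. Let $X$ be any polytope with $n \geq 2$ inequalities. Run \eqref{AS} from $x^c$ with steps of length $\delta \leq \frac12$, and let $E_k$ be the error in the objective. Put $\tau_k = \sum_{l<k} t_l$, and let $w_{k\alpha} = \sum_{l<k} e_{l\alpha}$ be the accumulated errors \eqref{update}. Summing \eqref{flow} gives
\begin{equation} \label{memory}
\sum_\alpha (z_{k\alpha} - w_{k\alpha})\nabla s_\alpha = \tau_kc.
\end{equation}

Suppose that $w_l \leq z_l/2$ for all $l < k$. The objective decreases, so \eqref{memory} gives $\sum_\alpha (z_{l\alpha} - w_{l\alpha})s_\alpha(x_k) \leq n$, and hence $z_l \leq 2nz_k$. As $e_l \leq 2\delta^2z_l$, we get $w_k \leq 4nk\delta^2z_k$. By induction, $w_k \leq z_k/2$ for all $k \leq 1/(8n\delta^2)$.

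For these $k$, equation \eqref{memory} yields $\tau_kE_k \leq n$ and $\tau_k||c||^*_{x_k} \leq \sqrt{n}$. Also $||c||^*_{x_k} \leq E_0$, since the unit ball of the local norm around $x_k$ is feasible. Therefore $t_k \geq \delta\max(1/E_0,\tau_k/\sqrt{n})$. For $\varepsilon \leq \frac12$ it follows that $\tau_k \geq n/(\varepsilon E_0)$ after at most $5\sqrt{n}\,\delta^{-1}\log(n/\varepsilon)$ steps, provided this number is at most $1/(8n\delta^2)$.

\begin{theorem}
Let $0 < \varepsilon \leq \frac12$. Started at the analytic center and run with steps of length $\delta = (40n^{3/2}\log(n/\varepsilon))^{-1}$, method \eqref{AS} achieves $E_k \leq \varepsilon E_0$ within $200n^2\log^2(n/\varepsilon)$ iterations. \qed
\end{theorem}

\section{Conclusion} \label{sec:conclusion}

Equation \eqref{memory} holds for all step lengths, and it explains the construction. It states that $x_k$ minimizes $F + \tau_k\langle c,\cdot \rangle + \sum_\alpha w_{k\alpha}s_\alpha$. Each discretization error thus leaves behind a permanent force which pulls the iterate towards a facet. The closer the facet, the larger the next error, and along a polygon the force grows geometrically. Once it is large, it presses the iterate onto a path with exponentially many turns.

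The same effect would by itself soon end this regime. The facets involved in the most frequent turns would attract the iterate so strongly that it would let go of the others. Equations \eqref{equalities} prevent this. Between two turns they send the same flow through all rows of the counter, and a given flow produces the largest error in the weakest row.

In summary, affine scaling needs $2^{L^{\Omega(1)}}$ iterations on some linear programs of encoding length $L$. This holds for each of the classical step length rules, from the analytic center, and already at constant relative accuracy. The neighbourhood of the central path can be enlarged, as in \cite{Hildebrand20}, but it cannot be dispensed with. We have not tried to optimize exponents. The method fails for steps of length of order $n^{-1/320}$ and succeeds for steps of length about $n^{-3/2}$, and the location of the threshold remains open.

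\end{document}
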